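\documentclass[aps,prl,preprint]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Localization at the Critical Edge Scale of the Unitary, $N$-Orbital Anderson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wegner's $N$-orbital model with broken time-reversal invariance, normalized to have the band $[-2,2]$, is proved to be localized in dimensions $d\le3$ whenever the single scaling parameter $N(|E|-2)^{(6-d)/4}$ exceeds a constant. In three dimensions this confines the mobility edge to $|E|\le 2+CN^{-4/3}$ at any fixed hopping, with no logarithmic correction. The same parameter is shown to govern the band tail from above and below.
\end{abstract}

\maketitle

\emph{Introduction}-- Ever since Anderson's work of 1958 \cite{anderson}, a central question about a disordered band has been where its mobility edge lies. Wegner's model \cite{wegner} supplies a large parameter for this question by placing $N$ orbitals on each site. At $N=\infty$ its density of states is a semicircle on $[-2,2]$. Akhanjee \cite{akhanjee} proposed a one-parameter localization criterion for the unitary case by expanding about the replica saddlepoint of a single grain. That expansion is not controlled, and the resulting criterion does not involve $N$.

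Several regimes are now understood rigorously. All states are localized if the hopping amplitude is below $cN^{-1/2}$ \cite{psss}. At fixed hopping in $d\ge3$, bulk states are delocalized on tori of size polynomial in $N$ \cite{dyyy}. Localization with the sharp bulk length is known for real chains \cite{drogin}, and lower bounds on the localization length reach the band edge in $d=1,2$ \cite{yangyin}. Recent preprints on the spectral type of the one-orbital Anderson model \cite{openai} do not treat the large-$N$ edge. The closest work is that of Sodin \cite{sodin} and of Liu and Zou \cite{liuzou}. For band matrices with unimodular entries in $d<4$, they identified the edge scale $N^{-4/(6-d)}$, with $N$ the band volume, and bounded the tails of the extreme eigenvalues. Tail bounds for Gaussian entries are given in Refs.~\cite{bvh,liuzou2}.

These edge results concern eigenvalues. A tail bound can be turned into localization by standard criteria, as is done for the Anderson model \cite{elgart}. However, the usual resolvent identities and the Wegner estimate of Ref.~\cite{psss} each lose a power of $N$. The tail must then be polynomially small, which misses the edge scale by a power of $\log N$. In this paper localization is proved at the edge scale itself, on the infinite lattice (Theorem 1). There the number of tail states per correlation volume stays bounded below as $N\to\infty$ (Theorem 2), so their resonances have to be controlled. The two new ingredients are a Wegner estimate that is uniform at the edge scale, and a multiscale analysis of a polynomial filter of the Hamiltonian in which no power of $N$ appears.

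\emph{Model}-- Let $d\in\{1,2,3\}$ and fix $0<s<1/(2d)$. Put $S_{xy}=s$ for nearest neighbors, $S_{xx}=S_0=1-2ds$, and $S_{xy}=0$ otherwise. The Hamiltonian on $\ell^2(\mathbb Z^d;\mathbb C^N)$ is Hermitian, centered and Gaussian, with
\begin{equation}
\E[H_{x\alpha,y\beta}H_{x'\alpha',y'\beta'}]
=\delta_{xy'}\delta_{\alpha\beta'}\delta_{yx'}\delta_{\beta\alpha'}\,S_{xy}/N .
\end{equation}
This is Wegner's phase invariant ensemble, with $E_0=2$ in the notation of Ref.~\cite{akhanjee}. Its law is invariant under $H\to-H$. Constants $C,c>0$ depend only on $d$ and $s$.

Let $P_x$ project onto site $x$, and write $A(x,y)=P_xAP_y$ and $\langle f\rangle_x=N^{-1}\Tr P_xf(H)$. The Hilbert--Schmidt norm is $\|\cdot\|_2$. Distances are in the maximum norm, and $\Lambda_r(x)$ is the cube of radius $r$ about $x$. The model is defined in the same way on any torus $X$ of side at least $3$. For a smaller cube $B$, the periodic operator $H^B$ keeps the blocks of $H$ inside $B$ and uses fresh independent blocks on the wrap-around bonds. Disjoint cubes thus carry independent operators.

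Energies $|E|\ge2\cosh\theta$, with $0<\theta\le1$, are described by
\begin{equation}
\xi=\theta^{-1/2},\qquad K=N\theta^{(6-d)/2},\qquad a=1/(8\xi).
\end{equation}
Here $\xi$ is the correlation length and $K$ is the scaling parameter. Note that $N\theta^3=K\xi^{-d}$. Throughout, $K\ge K_0$ for a sufficiently large constant $K_0$. In particular $K$, $\theta^{-1}$ and $\xi^3$ are at most $N$.

\emph{Chebyshev expansion}-- Define $U_0=1$, $U_1=\lambda$ and $U_{k+1}=\lambda U_k-U_{k-1}$, so that $U_k(2\cosh\theta)=\sinh((k+1)\theta)/\sinh\theta$. These polynomials satisfy
\begin{align}
U_kU_l&=U_{|k-l|}+U_{|k-l|+2}+\dots+U_{k+l},\label{prod}\\
\frac{U_{n+1}(\lambda)-U_{n+1}(\lambda')}{\lambda-\lambda'}&=\sum_{k+l=n}U_k(\lambda)U_l(\lambda').\label{dd}
\end{align}
``Coefficients'' will always refer to the basis $U_k$.

By the recursion, $U_k(H)$ is obtained from the word $H^k$ by summing over all sets of disjoint pairs of neighboring letters, each chosen pair being replaced by $-1$. The Wick contraction of two neighboring letters is $+1$, because $\sum_yS_{xy}=1$. By inclusion--exclusion, the average of a product of traces of factors $U_k(H)$ and $P_x$ is therefore the sum over those pairings that join no two neighboring letters of the same factor. Every such term is nonnegative. This expansion and its reduction to cubic diagrams follow Refs.~\cite{sodin,liuzou,liuzou2}. The version needed here also controls the spatial extent of the diagrams.

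\textbf{Lemma 1.} \emph{There is $c_0>0$ with the following property. Let $n\ge1$ with $n\theta\le c_0K$, let all tori have side at least $\sqrt n$, and let $f$ have degree at most $n$ and coefficients in $[0,1]$. Then
\begin{equation}
\sum_ye^{2a|x-y|}\,\E\|P_yf(H)P_x\|_2^2\le CN\theta^{-1}e^{\theta n}.\label{L1a}
\end{equation}
If $x\in B$ has distance at least $r$ from the boundary sites of $B$, then
\begin{equation}
\E\|(f(H)-f(H^B))P_x\|_2^2\le CN\theta^{-1}e^{\theta n-2ar}.\label{L1b}
\end{equation}}

\emph{Proof.} A pairing for $\E\Tr P_xU_k(H)P_yU_l(H)$, with $k,l\le n$, glues a polygon into an orientable one-face map. The map has at most $n$ edges and two marked corners, and its only possible leaves are at these corners. If its genus is $g$, the orbital sums give $N^{1-2g}$. The site sums label the vertices, with a factor $S$ on each edge.

Attach a leg of length zero at each marked corner. Split every vertex of degree above three into trivalent vertices joined by edges of length zero. Erase the vertices of degree two, adding the lengths. The result is a one-face \emph{diagram} with two leaves, $4g$ trivalent vertices and $6g+1$ edges. The edges have lengths $t_e\ge0$ with $\sum t_e\le n$. The diagram and its lengths determine $k$, $l$ and the pairing. A labeling assigns to each edge a walk of $t_e$ steps.

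There are at most $(Cg)^{2g}$ diagrams of genus $g\ge1$, and one of genus zero. Indeed, cutting the $2g$ edges outside a spanning tree leaves one of at most $4^{4g}$ rooted plane binary trees. The second leaf and the regluing can be chosen in at most $(4g+1)(4g-1)!!$ ways.

No edge is a loop, since a loop at a trivalent vertex would bound a face of its own. Order the vertices, starting from a leaf, so that each subsequent vertex has an earlier neighbor. Each vertex then has at most two edges to later vertices. Give these edges different colors, using two colors in all. Each color class is a forest, because the earliest vertex of a cycle has two later edges in the cycle. Extending the two forests gives \emph{two spanning trees with disjoint complements}. Each complement has $2g$ edges.

Let $\rho$ be the diameter of a $t$-step walk, lifted to $\mathbb Z^d$. Let $\tilde S_t(u,w)$ be the symmetric kernel obtained by weighting the walks from $u$ to $w$ with $e^{2a\rho}$. For $t\le n$,
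\begin{equation}
\sum_w\tilde S_t(u,w)\le Ce^{\theta t/2},\qquad
\tilde S_t(u,w)\le C(1+t)^{-d/2}e^{\theta t/2}.\label{heat}
\end{equation}
To see this, apply Doob's inequality to each coordinate, which gives $\E e^{4a\rho}\le8d\,e^{32a^2t}=8d\,e^{\theta t/2}$. This proves the first bound. For the second, split the walk into halves and use $e^{2a\rho}\le(e^{4a\rho'}+e^{4a\rho''})/2$. In each term, bound the unweighted half by the heat kernel estimate $C(1+t)^{-d/2}$, which holds up to the square of the side, and sum over the other half.

Now fix the label $x$ and weight each labeling by $\exp(2a\sum_e\rho_e)$. Use the first bound in Eq.~(\ref{heat}) on a spanning tree and the second on its complement. The geometric mean over the two trees bounds the sum over labelings by
\[
C^{g+1}e^{\theta n/2}\prod\nolimits'(1+t_e)^{-d/4},
\]
where the product runs over the $4g$ edges of the two complements. For $0<\mu\le1$, insert $e^{\mu n}\prod_ee^{-\mu t_e}\ge1$ and sum over the lengths. These $4g$ edges give $C\mu^{-1+d/4}$ each, and the other $2g+1$ give $C/\mu$ each. Choose $\mu=\max(\theta/2,g/n)$, so that $g/\mu\le n$ and $e^{\mu n}\le e^{\theta n/2+g}$. The total of genus $g$ is then at most
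\begin{equation}
CN^{1-2g}(Cg)^{2g}e^{\theta n}\mu^{-1-(6-d)g}\le CN\theta^{-1}e^{\theta n}(Cn\theta/K)^{2g}.\label{genus}
\end{equation}
This is summable in $g$ if $c_0$ is small. Since $|x-y|\le\sum_e\rho_e$, Eq.~(\ref{L1a}) follows.

For Eq.~(\ref{L1b}), expand the square into two pure terms and two mixed terms. The cancellation of neighboring letters holds in all four. Labelings that avoid the boundary sites of $B$ have the same weight in each term, and so they cancel. The remaining labelings enter the mixed terms with a minus sign and can be dropped there. In the pure terms they satisfy $\sum_e\rho_e\ge r$, so Eq.~(\ref{genus}) applies with the extra factor $e^{-2ar}$. $\square$

\emph{Resonances in the tail}-- Let $X$ be a torus of side at least $4\xi$, and let $(\lambda_i,\psi_i)$ be the eigenpairs of $H$. For a polynomial or bounded smooth $F$, Gaussian integration by parts gives the loop equation
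\begin{equation}
\E\sum_i\lambda_iF(\lambda_i)=\E\sum_{i,j}w_{ij}\frac{F(\lambda_i)-F(\lambda_j)}{\lambda_i-\lambda_j},\qquad
w_{ij}=\frac1N\sum_{x,y}S_{xy}\|\psi_i(x)\|^2\|\psi_j(y)\|^2 .\label{loop}
\end{equation}
The quotient means $F'$ at equal arguments. The equation will be used twice. Put $\nu=\lceil1/\theta\rceil$.

\textbf{Lemma 2.} \emph{If $f=\sum_{k\le4\nu}b_kU_k$, then $\|\langle f\rangle_x-b_0\|_{L^2}\le C\theta\max_{k\ge1}|b_k|$.}

\emph{Proof.} Let $\omega_k=\E\langle U_k\rangle_x\ge0$, which vanishes for odd $k$. Take $F=U_{n+1}$ in Eq.~(\ref{loop}), and use Eq.~(\ref{dd}) and translation invariance. For $n\ge1$ this gives
\begin{equation}
\omega_{n+2}-\omega_n=\sum_{k+l=n;\ k,l\ge1}\ \sum_yS_{xy}\,\E\langle U_k\rangle_x\langle U_l\rangle_y .\label{mono}
\end{equation}
All terms on the right are nonnegative. Hence $\omega_2\le\omega_4\le\cdots$, and
\[
S_0\sum_{k,l=1}^{4\nu}\E\langle U_k\rangle_x\langle U_l\rangle_x\le\omega_{8\nu+2}.
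\]
It remains to show that $\omega_{8\nu+2}\le C\theta^2$. Let $h=\sum_{k=5\nu}^{6\nu}U_k$. At least $\nu^2/2$ of the products in $h^2$ have indices of equal parity. By Eq.~(\ref{prod}), each of these contains the $\nu$ polynomials $U_{8\nu+2},U_{8\nu+4},\dots,U_{10\nu}$. Thus $\nu^3\omega_{8\nu+2}/2\le\E\langle h^2\rangle_x\le C/\theta$, by Lemma 1. $\square$

The second use gives a Wegner estimate \cite{wegner81} in which $N$ enters only through $K$.

\textbf{Lemma 3.} \emph{For $E>2$ and $0<\eps\le1/4$,
\begin{equation}
\E\,\#\{i:|\lambda_i-E|\le\eps(E-2)\}\le C\eps K^2(|X|/\xi^d)^2 .\label{wegnerest}
\end{equation}}

\emph{Proof.} The idea is to take a steep step for $F$ in Eq.~(\ref{loop}). The diagonal terms then count resonances, while the repulsion from the band nearly cancels the left side. To bound this repulsion from below, introduce the polynomials
\[
V=\frac{U_\nu}{\nu+1},\qquad Q=\frac{1-V}{2-\lambda},\qquad W=\frac{1-V^2}{2-\lambda}=2Q-(2-\lambda)Q^2 .
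\]
By Eqs.~(\ref{prod}) and (\ref{dd}),
\[
Q=\sum_{j<\nu}\frac{\nu-j}{\nu+1}U_j,\qquad
W=\sum_{k\le\nu}\sum_{j<2k}\frac{2k-j}{(\nu+1)^2}U_j,\qquad
U_\nu^2=\sum_{k\le\nu}U_{2k}.
\]
So $W$ has coefficients in $[0,1]$ and constant coefficient $\nu/(\nu+1)$. The polynomials $Q^2$ and $U_\nu^4$ have constant coefficient at most $\nu+1$, and their other coefficients are at most $(\nu+1)^2$. Lemma 2 yields
\begin{equation}
\|1-\langle W\rangle_y\|_{L^2}\le C/\nu,\qquad
\|\langle Q^2\rangle_y\|_{L^2}\le C\nu,\qquad
\|\langle V^4\rangle_y\|_{L^2}\le C/\nu^3 .\label{three}
\end{equation}
For $\lambda>2$ and every real $\lambda'$,
\begin{equation}
\varphi_\lambda(\lambda'):=\frac{\mathbf 1(\lambda'\le2)}{\lambda-\lambda'}\ge W(\lambda')-(\lambda-2)Q(\lambda')^2-2(\nu+1)^2V(\lambda')^4 .
\end{equation}
For $\lambda'\le2$ this follows from $1/z\ge2Q-zQ^2$ with $z=\lambda-\lambda'>0$. For $\lambda'>2$ it follows from $W\le\sum_{j<2\nu}U_j\le2U_\nu^2$ and $V\ge1$. Consequently
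\begin{equation}
\lambda/2-\langle\varphi_\lambda\rangle_y\le\big(1+\nu^2(\lambda-2)\big)Y_y,\label{drift}
\end{equation}
where $Y_y=|1-\langle W\rangle_y|+\nu^{-2}(\frac12+\langle Q^2\rangle_y)+2(\nu+1)^2\langle V^4\rangle_y$. This variable does not depend on $\lambda$, and $\|Y_y\|_{L^2}\le C/\nu$.

Choose a smooth $F$ with $F(-\infty)=0$ and $0\le F'\le\nu^2$. Let $F'=\nu^2$ on the window in Eq.~(\ref{wegnerest}), and $F'=0$ outside the concentric window of twice the width. Then $F(\lambda)\le8\eps\nu^2(\lambda-2)_+$. Convexity gives $V(\lambda)\ge1+\nu^2(\lambda-2)/6$ for $\lambda\ge2$. Hence $F(\lambda)(1+\nu^2(\lambda-2))\le C\eps V(\lambda)^4$.

Every term on the right of Eq.~(\ref{loop}) is nonnegative. Keep only the diagonal terms and the pairs with exactly one eigenvalue above $2$. Equations (\ref{drift}) and (\ref{three}) give
\begin{align*}
\E\sum_iw_{ii}F'(\lambda_i)&\le2\,\E\sum_{i:\lambda_i>2}F(\lambda_i)\sum_{x,y}S_{xy}\|\psi_i(x)\|^2\Big(\frac{\lambda_i}2-\langle\varphi_{\lambda_i}\rangle_y\Big)\\
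&\le C\eps N\sum_{x,y}S_{xy}\,\E\big[\langle V^4\rangle_xY_y\big]\le C\eps N|X|\nu^{-4}.
\end{align*}
Finally, $w_{ii}\ge S_0/(N|X|)$ by the Cauchy--Schwarz inequality. The expected count is therefore at most $C\eps N^2|X|^2\theta^6$, which is Eq.~(\ref{wegnerest}). $\square$

\emph{Multiscale analysis}-- Fix $E\ge2\cosh\theta$. With $m=\lceil3\theta^{-1}\log K\rceil$, define
\begin{equation}
p(\lambda)=U_m(\lambda)^2/U_m(E)^2,\qquad A=p(H),\qquad R=(1-A)^{-1}.
\end{equation}
The filter $p$ equals one at $\pm E$ and is small on the band. The operators $A^B$ and $R^B$ are defined in the same way from $H^B$. The induction follows the pattern of Refs.~\cite{msa}, applied to $A$ in place of $H$. Its scales are
\[
L_k=100^k\lceil\xi\log^2K\rceil,\qquad\ell_k=L_k/\xi,\qquad\eps_k=K^{-3\cdot2^k}.
\]
As $K\to\infty$, uniformly in $k$,
\begin{equation}
\eps_kK^2\ell_k^6\to0,\qquad\eps_k^{-123}\ell_k^3e^{-\ell_k/4}\to0 .\label{small}
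\end{equation}
Since $U_m(E)\ge ce^{m\theta}/\theta$, Lemma 1 with $f=U_m^2$ and $n=2m$ gives, on tori of side at least $L_0$,
\begin{equation}
\sum_ye^{2a|x-y|}\E\|A(y,x)\|_2^2\le\frac{C}{K^5\xi^d},\qquad
\E\|(A-A^B)P_x\|_2^2\le\frac{Ce^{-2ar}}{K^5\xi^d}.\label{Abound}
\end{equation}
The polynomial $p$ is even, lies in $[0,1/2]$ on $[-2,2]$, and is convex on $[2,\infty)$. Thus $|1-p(\lambda)|\ge\big||\lambda|-E\big|/(2E-4)$ for $|\lambda|\ge2$. By Lemma 3, for $\eps\le1/8$,
\begin{equation}
\Prob(\|R\|>1/\eps)\le C\eps K^2(|X|/\xi^d)^2 .\label{Rbound}
\end{equation}
For $B=\Lambda_{4L}(x)$, let $\chi$ and $\eta$ be the indicators of $\Lambda_L(x)$ and $\Lambda_{2L}(x)$. Put $\gamma(B)=\|(1-\eta)R^B\chi\|$.

\textbf{Lemma 4.} \emph{For $L=L_k$ and every $k\ge0$, $\Prob(\gamma(B)>\eps_k^{20})\le\eps_k$.}

\emph{Proof.} For $k=0$, let $h$ be the distance from $\Lambda_L(x)$. Equation (\ref{Abound}) gives $\E\|e^{ah}A^Be^{-ah}\|_2^2\le C\ell_0^3K^{-5}$. So this norm is at most $1/2$, except with probability at most $K^{-3}$. The Neumann series then gives $\gamma\le2e^{-aL_0}\le K^{-60}$.

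For the induction step write $L=L_k$, $\ell=\ell_k$, $\eps=\eps_k$ and $L'=100L$. Let $X$ be the periodic cube $\Lambda_{4L'}(0)$, and put $r_j=L'+10jL$. For $1\le j\le7$, the shell $\Sigma_j=\{y:\big||y|-r_j\big|\le L\}$ is covered by the boundedly many cubes $\Lambda_L(x)$ with $x\in L\mathbb Z^d$ and $|x|=r_j$. Call the shell \emph{good} if $\gamma(B)\le\eps^{20}$ for all the corresponding cubes $B=\Lambda_{4L}(x)$. Different shells are independent, so three or more fail to be good with probability at most $C\eps^3$.

Require in addition, for all these cubes, that
\begin{equation}
\|R\|,\ \|R^B\|,\ \|A\|,\ \|A^B\|\le\eps^{-3},\qquad\|(A-A^B)\eta\|,\ \|A_{>L}\|_2\le\eps^{60}.\label{event}
\end{equation}
Here $A_{>L}$ retains the blocks of $A$ that join sites more than $L$ apart. By Eqs.~(\ref{Abound}) and (\ref{Rbound}) and Markov's inequality, Eq.~(\ref{event}) fails with probability at most $C\eps^3K^2\ell^6+C\eps^{-120}\ell^3e^{-\ell/4}$. By Eq.~(\ref{small}), the total probability excluded is at most $\eps^2=\eps_{k+1}$.

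On the remaining event let $\psi=R\phi$, where $\phi$ is a unit vector supported in $\Lambda_{L'}(0)$. For each cube $B$,
\[
(1-A)\eta R^B\chi=\chi-(1-A^B)(1-\eta)R^B\chi-(A-A^B)\eta R^B\chi .
\]
The range of the left side is orthogonal to $\psi$, because $\eta(1-A)\psi=0$. Therefore
\[
\|\chi\psi\|\le\|1-A^B\|\,\gamma(B)\,\|\mathbf 1_B\psi\|+\eps^{57}\|\psi\| .
\]
Let $\sigma_j$ be the indicator of $|y|>r_j$. For a good shell, summing over its cubes gives
\[
\|\mathbf 1_{\Sigma_j}\psi\|\le C\eps^{17}\|\sigma_{j-1}\psi\|+C\eps^{57}\|\psi\|.
\]
Next, $\sigma_j(1-A)\psi=0$ implies $\sigma_j\psi=R[\sigma_j,A]\psi$. On vectors supported outside $\Sigma_j$, the commutator involves only blocks of $A_{>L}$. So for a good shell,
\[
\|\sigma_j\psi\|\le\|R\|\big(2\|A\|\,\|\mathbf 1_{\Sigma_j}\psi\|+\eps^{60}\|\psi\|\big)\le C\eps^{11}\|\sigma_{j-1}\psi\|+C\eps^{51}\|\psi\| .
\]
For any shell, $\|\sigma_j\psi\|\le\|\sigma_{j-1}\psi\|$. At least five shells are good and $\|\psi\|\le\eps^{-3}$, so $\|\sigma_7\psi\|\le C\eps^{48}\le\eps_{k+1}^{20}$. Since $r_7\le2L'$, this is the required bound on $\gamma(X)$. $\square$

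\emph{The mobility edge}-- The decay in Lemma 4 eventually beats every power of $N$. From that scale on, the fractional moment method \cite{fmm} applies and gives the main result.

\textbf{Theorem 1.} \emph{There is $K_0=K_0(d,s)$ such that the following holds whenever $0<\theta\le1$ and $N\theta^{(6-d)/2}\ge K_0$. For every bounded open interval $I\subset\{|E|>2\cosh\theta\}$ and all $x,y\in\mathbb Z^d$,
\begin{equation}
\E\sup_{|F|\le1}\|P_xF(H)\mathbf 1_I(H)P_y\|\le N^C|I|^{1/2}\exp\Big(-\frac{|x-y|}{\xi\log^9N}\Big).\label{main}
\end{equation}
Almost surely, the spectrum in $|E|>2\cosh\theta$ is pure point, with a basis of exponentially decaying eigenfunctions.}

The supremum is over Borel functions, so it includes $F(H)=e^{-itH}$ for all $t$. Define the mobility edge $E_c$ as the infimum of the $E'\ge0$ for which the spectrum in $|E|>E'$ is almost surely pure point. Choosing $K=K_0$ in three dimensions gives
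\begin{equation}
E_c\le2+2(K_0/N)^{4/3}\qquad(d=3,\ N\ge K_0).\label{edge}
\end{equation}

\emph{Proof.} By symmetry take $E\ge2\cosh\theta$, and let $G=(E-H)^{-1}$ on a torus. The variables $v_x=N^{-1}\Tr H(x,x)$ are Gaussian with variance $S_0/N^2$. They are independent of each other and of the rest of $H$. A common shift of all of them shows that a fixed $E$ is almost surely not an eigenvalue of $H$ or of any restriction of $H$.

\emph{(i) A priori bound.} Fix sites $u,w$, and condition on everything except $v=(v_u+v_w)/2$. By the Schur complement formula, the compression of $G$ to these sites is $(Z-v)^{-1}$, where $Z$ is a fixed Hermitian matrix of size at most $2N$. The density of $v$ is at most $CN$, so $\Prob(\|G(u,w)\|>t)\le CN^2/t$. Hence
\begin{equation}
\E_{v_u,v_w}\|G(u,w)\|^{1/2}\le CN .\label{apriori}
\end{equation}

\emph{(ii) One cube.} Let $D$ be a constant to be chosen; the constants $C$ below do not depend on it. Take the least $k$ with $\eps=\eps_k\le N^{-D}$. Then $2^k\le D\log N$, so $L=L_k\le2D^7\xi\log^9N$. Let $B=\Lambda_{4L}(x)$ and $|u-x|=4L$.

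Write $G^B=q(H^B)R^B$, where $q=(1-p)/(E-\lambda)$. By Eq.~(\ref{dd}), the coefficient of $U_j$ in $q$ is $U_m(E)^{-2}\sum_{j/2<i\le m}U_{2i-1-j}(E)$, which lies in $[0,1]$. Lemma 1 therefore gives
\[
\E\|P_uq(H^B)\|^2\le N^C,\qquad\E\|P_uq(H^B)\eta\|^2\le N^Ce^{-\ell_k/2}.
\]
Moreover,
\[
\|G^B(u,x)\|\le\|P_uq(H^B)\|\,\gamma(B)+\|P_uq(H^B)\eta\|\,\|R^B\| .
\]
By Lemma 4, Eqs.~(\ref{small}) and (\ref{Rbound}), and Markov's inequality, this is at most $N^C\eps$ outside an event of probability $C\eps$. On that event use Eq.~(\ref{apriori}) and the Cauchy--Schwarz inequality. The result is
\begin{equation}
\E\|G^B(u,x)\|^{1/4}\le N^C\eps^{1/4}.\label{onecube}
\end{equation}

\emph{(iii) Iteration.} On a large torus put $\tau(x,y)=\E\|G(x,y)\|^{1/8}$. Let $B^+=\Lambda_{4L+1}(x)$ and $y\notin B^+$. The resolvent identity gives
\[
G(x,y)=P_xG^B\,\Theta\,GP_y,\qquad\Theta=\mathbf 1_BH-H^B\mathbf 1_B .
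\]
The nonzero blocks $\Theta(u,u')$ have $|u-x|=4L$ and $u'\in B^+$.

To decouple the factors, use a variant of the resampling in Ref.~\cite{fmm}. Form $\hat H$ by replacing all blocks inside $B^+$ with independent copies, conditioned to have norm at most $N^2$. The conditioning event has probability at least $1/2$, so $\E\|\hat G(w,y)\|^{1/8}\le2\tau(w,y)$. With $J=1+G(H-\hat H)$ one has $G=J\hat G$, and thus
\[
G(x,y)=\sum_{u,u',w\in B^+}G^B(x,u)\,\Theta(u,u')\,J(u',w)\,\hat G(w,y).
\]
Condition on $\hat H$. The factors $G^B$ and $\Theta$ are independent of $\hat H$, and so are all $v_u$ with $u\in B^+$. Apply H\"older's inequality, using Eq.~(\ref{onecube}) for $G^B$, Eq.~(\ref{apriori}) for the resolvent in $J$, and Gaussian moments for the blocks of $\Theta$ and $H-\hat H$. This gives
\[
\tau(x,y)\le(NL)^C\eps^{1/8}\max_{w\in B^+}\tau(w,y).
\]
Choose $D$ large, and then $K_0$ large, so that $L\le N$ and the prefactor is at most $1/N$. Iterating, and ending with Eq.~(\ref{apriori}), yields
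\begin{equation}
\tau(x,y)\le N^C\exp\big(-4|x-y|/(\xi\log^9N)\big).\label{tau}
\end{equation}

\emph{(iv) Eigenfunctions.} This step adapts the rank-one argument of Ref.~\cite{aw} to rank $N$. On the torus, vary $v=v_x$ and choose analytic eigenpairs $(\lambda_i,\psi_i)$. Put $\alpha_i=\|\psi_i(x)\|$ and $\beta_i=\|\psi_i(y)\|$. Then $d\lambda_i/dv=\alpha_i^2$ and $\sum\alpha_i^2=\sum\beta_i^2=N$. The supremum $\mathcal C(x,y)$ in Eq.~(\ref{main}) is at most $\sum_{\lambda_i\in I}\alpha_i\beta_i$. H\"older's inequality gives
\[
\mathcal C(x,y)^2\le N\sum_{\lambda_i\in I,\ \alpha_i>0}\alpha_i^2\,(\beta_i/\alpha_i)^{1/16}.
\]
Let $G'$ be the resolvent with $v$ replaced by an independent copy $v'$. If $\lambda_i(v)=E$, then $\psi_i=(v-v')G'P_x\psi_i$, and so $\beta_i/\alpha_i\le|v-v'|\,\|G'(y,x)\|$. For given $E$ there are at most $N$ such pairs $(i,v)$, because $\det(E-H)$ is a nonzero polynomial in $v$ of degree at most $N$. Average over $v$, changing variables to $E=\lambda_i(v)$ on each nonconstant branch. The density of $v$ times $|v-v'|^{1/16}$ is at most $CN(1+|v'|)$. The Cauchy--Schwarz inequality in the remaining variables then gives
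\[
\E\,\mathcal C(x,y)^2\le CN^3\int_I\tau(x,y)^{1/2}\,dE .
\]
With Eq.~(\ref{tau}), this proves Eq.~(\ref{main}) on all large tori.

On $\mathbb Z^d$ the blocks of $H$ almost surely grow at most logarithmically. Hence $H$ is essentially self-adjoint on finitely supported vectors, and it is the strong resolvent limit of the periodic operators. Since $I$ is open, the supremum may be taken over continuous $F$ compactly supported in $I$. Fatou's lemma then gives Eq.~(\ref{main}). By the Borel--Cantelli lemma, $\mathcal C(x,y)$ almost surely decays exponentially in $y$ for each $x$. The RAGE theorem \cite{aw} excludes continuous spectrum in $I$. Each eigenprojection $\Pi$ in $I$ satisfies $\|\Pi(x,y)\|\le\mathcal C(x,y)$, so its range is spanned by exponentially decaying vectors. Countably many intervals $I$ cover the region. $\square$

\emph{The band tail}-- The region in Theorem 1 is not a pseudogap that empties as $N\to\infty$. Let $\mathcal N$ be the density of states on $\mathbb Z^d$, defined by $\int f\,d\mathcal N=\E\langle f\rangle_0$. The mean number of tail states in a correlation volume is $\mathfrak n=N\xi^d\mathcal N(|\lambda|>2\cosh\theta)$.

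\textbf{Theorem 2.} \emph{If $K\ge K_0$ and $\theta$ is below a constant $\theta_0$, then $e^{-CK}\le\mathfrak n\le e^{-cK}$.}

\emph{Proof.} Polynomial averages agree on $\mathbb Z^d$ and on large tori, so Lemmas 1 and 2 apply. For the upper bound take $f=U_j^2$ with $j=\lfloor c_0K/(2\theta)\rfloor$. Lemma 1 gives
\[
\mathfrak n\le CN\xi^d\theta^{-1}e^{2j\theta}U_j(2\cosh\theta)^{-4}\le CKe^{-2j\theta}.
\]

For the lower bound let $T=\lfloor1/(100\theta)\rfloor$ and $n=24gT$. The number of rooted orientable one-face cubic maps of genus $g$ is $2(6g-3)!/(12^gg!(3g-2)!)\ge(cg)^{2g}$ \cite{walsh}. Attach a leg to the root edge, and subdivide each of the resulting $6g-1$ edges into between $T$ and $2T$ steps. This produces distinct pairings that contribute to $\omega_2,\dots,\omega_n$. Confine the $4g-1$ trivalent vertices to within $\sqrt T$ of the leaf. By the local limit theorem each edge then has weight at least $cT^{-d/2}$. Using also the monotonicity from Eq.~(\ref{mono}),
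\[
n\omega_n\ge(cg/N)^{2g}(cT^{1-d/2})^{6g-1}T^{(4g-1)d/2}\ge T^{-1}(c_1g/K)^{2g}.
\]
Take $g=\lceil eK/c_1\rceil$. By Eq.~(\ref{prod}),
\begin{equation}
\int U_n^4\,d\mathcal N\ge(n/2)^3\omega_n\ge c\theta^{-1}e^{2g}.\label{lower}
\end{equation}
The band contributes much less. On $[-2,2]$ one has $|V'|\le\nu^2/2$, so $|V|\ge1/2$ within $\nu^{-2}$ of $\pm2$. The last bound in Eq.~(\ref{three}), with $\theta$ replaced by $2\sqrt t$, shows that $\mathcal N(\big||\lambda|-2\big|\le t)\le Ct^{3/2}$ for $\theta^2\le t\le1/4$. Also $|U_n|\le(n+1)e^{n\theta}$ for $|\lambda|\le2\cosh\theta$, and $|U_n|\le C(2-|\lambda|)^{-1/2}$ for $|\lambda|<2$. A dyadic sum bounds the contribution of $|\lambda|\le2\cosh\theta$ by
\[
C(n^4\theta^3e^{4n\theta}+\theta^{-1})\le C\theta^{-1}g^4e^g.
\]
For large $K$, at least half of the integral in Eq.~(\ref{lower}) therefore comes from the tail.

Finally apply Lemma 1 to $U_n^4/(n+1)^2$, with $\theta$ replaced by $C_1\theta$. This multiplies $K/\theta$ by $C_1^{(4-d)/2}$, so the hypothesis holds for a large constant $C_1$. It follows that $\int U_n^8\,d\mathcal N\le\theta^{-5}e^{CK}$. The Cauchy--Schwarz inequality gives $\mathcal N(|\lambda|>2\cosh\theta)\ge\theta^3e^{-CK}$, and so $\mathfrak n\ge Ke^{-CK}$. $\square$

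\emph{Discussion}-- A localization criterion in terms of one scaling parameter, as sought in Ref.~\cite{akhanjee}, thus holds for the unitary model. The parameter is $K\asymp N(|E|-2)^{(6-d)/4}$, which combines the energy with the number of orbitals. By Theorem 2, the number of tail states per correlation volume is of order one when $K$ is a constant. The condition $K\ge K_0$ therefore covers the whole regime in which these states are dilute, up to the value of the constant. Step (iv) holds on all large tori as well. Together with the bulk delocalization of Ref.~\cite{dyyy}, it places the three-dimensional transition on tori of polynomial size at the band edge as $N\to\infty$.

Equation (\ref{edge}) is a one-sided bound. It is natural to expect that $|E_c-2|\le CN^{-4/3}$ in three dimensions, but the existence of extended states that close to the edge is not proved here. The factor $\log^9N$ in the localization length comes from the passage to fractional moments and should not be intrinsic. It does not affect the range of energies.

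The restrictions on symmetry and dimension enter through the diagram estimates. In the real ensemble, twisted loops are allowed and shift the band edge \cite{liuzou}. For $d\ge4$, the sums $\sum_te^{-\mu t}(1+t)^{-d/4}$ cease to scale as $\mu^{-1+d/4}$. In both cases a filter centered on the renormalized edge would be needed to reach the critical scale.

\begin{thebibliography}{99}
\bibitem{anderson} P. W. Anderson, Phys. Rev. \textbf{109}, 1492 (1958).
\bibitem{wegner} F. Wegner, Phys. Rev. B \textbf{19}, 783 (1979); R. Oppermann and F. Wegner, Z. Phys. B \textbf{34}, 327 (1979); L. Sch\"afer and F. Wegner, Z. Phys. B \textbf{38}, 113 (1980).
\bibitem{akhanjee} S. Akhanjee, arXiv:1109.4539.
\bibitem{psss} R. Peled, J. Schenker, M. Shamis, and S. Sodin, arXiv:1608.02922.
\bibitem{dyyy} S. Dubova, F. Yang, H.-T. Yau, and J. Yin, arXiv:2507.20274.
\bibitem{drogin} R. Drogin, \emph{Localization of one-dimensional random band matrices}, preprint (2025).
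\bibitem{yangyin} F. Yang and J. Yin, arXiv:2505.11993.
\bibitem{openai} OpenAI, \emph{Absolutely Continuous Spectrum for Weak-Disorder Anderson Models in Dimensions at Least Three}, and \emph{Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder}, preprints at github.com/openai/math (2026).
\bibitem{sodin} S. Sodin, Ann. Math. \textbf{172}, 2223 (2010); O. N. Feldheim and S. Sodin, Geom. Funct. Anal. \textbf{20}, 88 (2010).
\bibitem{liuzou} D.-Z. Liu and G. Zou, arXiv:2401.00492.
\bibitem{bvh} T. Brailovskaya and R. van Handel, arXiv:2401.06284.
\bibitem{liuzou2} D.-Z. Liu and G. Zou, arXiv:2508.17838 and arXiv:2604.20215.
\bibitem{elgart} A. Elgart, Duke Math. J. \textbf{146}, 331 (2009).
\bibitem{wegner81} F. Wegner, Z. Phys. B \textbf{44}, 9 (1981).
\bibitem{msa} J. Fr\"ohlich and T. Spencer, Commun. Math. Phys. \textbf{88}, 151 (1983); H. von Dreifus and A. Klein, \emph{ibid.} \textbf{124}, 285 (1989); F. Germinet and A. Klein, \emph{ibid.} \textbf{222}, 415 (2001).
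\bibitem{fmm} M. Aizenman and S. Molchanov, Commun. Math. Phys. \textbf{157}, 245 (1993); M. Aizenman, J. Schenker, R. Friedrich, and D. Hundertmark, \emph{ibid.} \textbf{224}, 219 (2001); M. Aizenman, A. Elgart, S. Naboko, J. Schenker, and G. Stolz, Invent. Math. \textbf{163}, 343 (2006).
\bibitem{aw} M. Aizenman, Rev. Math. Phys. \textbf{6}, 1163 (1994); M. Aizenman and S. Warzel, \emph{Random Operators} (AMS, Providence, 2015), Chaps. 2 and 7.
\bibitem{walsh} T. R. S. Walsh and A. B. Lehman, J. Combin. Theory B \textbf{13}, 192 (1972).
\end{thebibliography}
\end{document}
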